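\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\def\R{{\bf R}}
\def\Z{{\bf Z}}
\def\N{{\bf N}}
\def\Q{{\bf Q}}
\def\U{{\bf U}}
\def\Sg{\Sigma}
\def\Lm{\Lambda}
\def\lm{\lambda}
\def\ep{\epsilon}
\def\A{{\cal A}}
\def\E{{\cal E}}
\def\HH{{\cal H}}
\def\J{\widetilde{\cal J}}
\def\dist{{\rm dist}}
\def\hb{\hfill\vrule height0.18cm width0.14cm}
\numberwithin{equation}{section}
\title{Multiplicity and stability of closed characteristics with Liouville actions on compact convex hypersurfaces in $\R^{2n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
{\it Let $\Sg\subset\R^{2n}$ be a $C^3$ compact strictly convex hypersurface with finitely many geometrically distinct closed characteristics. We prove that if their actions form a Liouville vector, then there are exactly $n$ of them and all of them are irrationally elliptic. No symmetry, non-degeneracy or non-resonance is assumed. Thus a counterexample to the $n$-or-infinity conjecture, or to the irrational ellipticity conjecture, must have Diophantine actions.}
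\end{abstract}

{\bf Running title}: Closed characteristics with Liouville actions

\section{Introduction and main results}

Let $n\ge2$. We write $\HH(2n)$ for the set of $C^3$ hypersurfaces in $\R^{2n}$ which bound a compact convex neighborhood of the origin and have positive definite second fundamental form. Given $\Sg\in\HH(2n)$, let $H$ be the square of its gauge function. A {\it closed characteristic} $(\tau,y)$ on $\Sg$ is a solution of
\begin{equation}\label{1.1}
\dot y=JH'(y),\qquad H(y)=1,\qquad y(\tau)=y(0),
\end{equation}
where $\tau>0$ and $J$ is the standard symplectic matrix. In this parametrization the period $\tau$ equals the action $\frac12\int_0^\tau Jy\cdot\dot y\,dt$. Let $\J(\Sg)$ be the set of prime closed characteristics modulo time shift, and let $y^m=(m\tau,y)$.

Let $\varphi^t$ be the flow of $\dot z=JH'(z)$. The {\it Floquet multipliers} of a prime $(\tau,y)$ are the eigenvalues of $A_y=D\varphi^\tau(y(0))$. This matrix is the identity on the plane spanned by $y(0)$ and $\dot y(0)$, and is the linearized Poincar\'e map on the symplectic complement of that plane. We call $y$ {\it elliptic} if all its multipliers lie on the unit circle $\U$, and {\it irrationally elliptic} if its linearized Poincar\'e map is symplectically conjugate to a direct sum of $n-1$ plane rotations through irrational multiples of $\pi$. The hypersurface is {\it non-degenerate} if no linearized Poincar\'e map has a root of unity as an eigenvalue.

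We study two conjectures, stated as Conjectures 1.5 and 1.6 in \cite{WHL}. Both concern $\Sg\in\HH(2n)$ with $^\#\J(\Sg)<+\infty$.

(A) {\it $^\#\J(\Sg)=n$.}

(B) {\it Every closed characteristic in $\J(\Sg)$ is irrationally elliptic.}

For $n=2$, (A) is due to Hofer, Wysocki and Zehnder \cite{HWZ}, and (B) to Wang, Hu and Long \cite{WHL}. In \cite{LoZ} of 2002, Long and Zhu obtained $n$ closed characteristics in the non-degenerate case, and one elliptic closed characteristic whenever $\J(\Sg)$ is finite. In \cite{Wan} of 2008, Wang treated $\Sg=-\Sg$. He found $n-1$ non-hyperbolic closed characteristics when $\J(\Sg)$ is finite, and two elliptic ones when $^\#\J(\Sg)=n$.

The strongest results so far hold for smooth dynamically convex hypersurfaces and are due to \c Cineli, Ginzburg and G\"urel. In \cite{CGG1} of 2024 they proved $^\#\J(\Sg)\ge n$, proved (A) for non-degenerate symmetric $\Sg$, and determined the multipliers of a non-degenerate $\Sg$ with $^\#\J(\Sg)=n$ under a non-resonance condition. In \cite{CGG2} of 2026 they showed that a finite $\J(\Sg)$ contains two irrationally elliptic elements, and that it has at most $2n-3$ elements if $\Sg$ is non-degenerate and $n\ge3$. For non-degenerate $\Sg\subset\R^6$ with finite $\J(\Sg)$, Liu and Ou \cite{LiO} obtained three elliptic closed characteristics. Without finiteness there may be no elliptic one, at least on $C^2$ hypersurfaces, as Shibata \cite{Shi} has shown.

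Two phenomena escape the index methods. A degenerate closed characteristic whose iterates all have trivial critical groups does not enter the Morse relations. Moreover, two rotations with opposite angles can be deformed into a quadruple of multipliers off $\U$ without changing the index of any iterate. We exclude both under an arithmetic condition on the actions.

Call a vector $(\tau_1,\dots,\tau_p)$ of positive numbers {\it $\nu$-Liouville} if
\begin{equation}\label{1.2}
\max_{1\le j\le p}\dist(T,\tau_j\Z)\le T^{-\nu}\qquad\mbox{for arbitrarily large }T>0,
\end{equation}
and {\it Liouville} if this holds for every $\nu$. Call $y\in\J(\Sg)$ {\it visible} if some iterate of it has a non-zero critical group, cf. Definition 2.1.

{\bf Theorem 1.1.} {\it There is a number $\nu_n$, depending only on $n$, with the following property. Let $\Sg\in\HH(2n)$ satisfy $^\#\J(\Sg)<+\infty$, and suppose that the actions of the visible elements of $\J(\Sg)$ form a $\nu_n$-Liouville vector. Then $^\#\J(\Sg)=n$.}

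{\bf Theorem 1.2.} {\it Under the assumptions of Theorem 1.1, every closed characteristic in $\J(\Sg)$ is irrationally elliptic. In particular, $\Sg$ is non-degenerate.}

The theorems apply in particular when the vector of all the actions is Liouville. The ergodic examples of Katok \cite{Kat} are built by fast periodic approximation and belong to this regime, so the hypothesis does not force the flow to be integrable. The theorems can be restated as follows.

{\bf Corollary 1.3.} {\it If (A) or (B) fails for some $\Sg\in\HH(2n)$ with $^\#\J(\Sg)<+\infty$, then the actions $\tau_j$ of its visible closed characteristics satisfy $\max_j\dist(T,\tau_j\Z)>T^{-\nu_n}$ for all large $T$.}

Liouville vectors form a residual set. This remains true among the vectors whose reciprocals $1/\tau_j$ satisfy any prescribed homogeneous linear relations over $\Q$, so all resonances are allowed. They have measure zero, however, and we do not settle (A) or (B) for Diophantine actions.

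The proofs are given in \S5. In \S2 we set up the dual action on paths with free end points, and in \S3 we collect index formulae and linear estimates. The main work is in \S4. For $T$ as in (\ref{1.2}), we show that the homology of the dual action near time $T$ behaves as if $\varphi^T$ were the identity. We deduce that $D\varphi^T$ is close to the identity along every closed characteristic, visible or not.

Several ideas come from earlier work. Rigidity of pseudo-rotations under Liouville conditions is due to Bramham \cite{Bra} for the disc and to Ginzburg and G\"urel \cite{GiG} for projective spaces. Both use exponentially good approximations, and the latter first prove a return to the identity in the spectral norm. Our insertion and cutting of loops are modeled on the products of \cite{ChS} and \cite{GoH}. Coning off a cycle by a shortest closed characteristic is a variational form of the known bound on the lifetime of classes in filtered symplectic homology, cf. \cite{GiS}, \cite{AbK} and \cite{CGG1}. Lemma 3.1 is a form of the index jump of \cite{LoZ}, and Claim 2 in \S5 is in the spirit of Newman's theorem \cite{New}.

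We denote by $a\cdot b$ and $|a|$ the Euclidean product and norm, by $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ those of $L^2$, and by $\|\cdot\|_\infty$ the supremum norm. Matrices carry the operator norm. Homology has $\Z_2$-coefficients unless stated otherwise.

\section{Variational structure for closed characteristics}

From now on $\Sg\in\HH(2n)$ is fixed and $\J(\Sg)$ is finite. Let $a$ be the least action, and call the closed characteristics of action $a$ {\it shortest}. The flow $\varphi^t$ is $C^2$ away from the origin and homogeneous of degree one, so
\begin{equation}\label{2.1}
\varphi^t(p)=D\varphi^t(p)\,p .
\end{equation}
The Fenchel transform $L=H^*$ is homogeneous of degree two, and is $C^3$ away from the origin. Its Hessian is bounded and uniformly positive definite.

For $t>0$ let $E_t=L^2([0,t],\R^{2n})$. We regard $u\in E_t$ as the velocity of the path $z_u(s)=\int_0^su$, and put $v(u)=z_u(t)$. Let $\Lm_t=\ker v$ be the space of loops. The Clarke--Ekeland dual action is
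\[
Q=\E-\A,\qquad \E(u)=\int_0^tL(-Ju)\,ds,\qquad \A(u)=\frac12\int_0^tJz_u\cdot u\,ds .
\]
Its gradient on $E_t$ is
\begin{equation}\label{2.2}
J\left(L'(-Ju)-z_u+\tfrac12v(u)\right),
\end{equation}
and its gradient on $\Lm_t$ is obtained by subtracting the mean value. The non-zero critical points on $\Lm_t$ are the positive multiples of the velocities of the closed characteristics with period $t$. Along any non-zero orbit $z:[0,t]\to\R^{2n}$ of $\varphi$, the formal Hessian of $Q$ is
\[
h(w)=\int_0^tL''(H'(z))Jw\cdot Jw\,ds-2\A(w).
\]

We use two operations on paths. {\it Stretching} is the affine reparametrization of $z_u$ from $[0,t]$ to $[0,t']$. It preserves $v$ and $\A$, and multiplies $\E$ by $t/t'$. If $t'\ge t$, it is homotopic to adding a zero velocity at the beginning, or at the end, through maps which preserve $v$ and do not increase $Q$. For $u\in E_t$, $w\in\Lm_{t'}$ and $\theta\in[0,t]$, the {\it insertion} $u*_\theta w$ follows $u$ up to time $\theta$, then $w$, and then the rest of $u$. It is continuous in $(u,w,\theta)$, and
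\begin{equation}\label{2.3}
v(u*_\theta w)=v(u),\qquad Q(u*_\theta w)=Q(u)+Q(w).
\end{equation}
Plain concatenation is written $u*w$.

Put
\[
X_t=\{u\in\Lm_t\,|\,Q(u)<0\},\qquad V_t=H_*(\Lm_t,X_t)=\widetilde H_{*-1}(X_t).
\]
Stretched to $\Lm_1$, the set $X_t$ becomes the sublevel set $\{\E/\A<t\}$ in $\{\A>0\}$. In this way we regard $X_t$ as a subset of $X_{t'}$ for $t\le t'$. By Clarke's principle the minimum of $\E/\A$ is $a$, cf. \cite{Eke2}. Hence
\begin{equation}\label{2.4}
Q\ge0\quad\mbox{on }\Lm_t\quad\mbox{for }t\le a .
\end{equation}

{\bf Definition 2.1.} {\it For $(\tau,y)\in\J(\Sg)$ and $m\in\N$, let $K=\{\rho\,\dot y(\cdot+\theta)\,|\,\rho>0,\ \theta\in\R\}\subset\Lm_{m\tau}$. The critical group of $y^m$ is $C_*(y^m)=H_*(X_{m\tau}\cup K,X_{m\tau})$. The index $i(y^m)$ is the Morse index of $h$ on $\Lm_{m\tau}$ along $y$.}

Morse theory is applied after the standard finite dimensional reduction, cf. \cite{Eke1}, \cite{EkH} and \S3 of \cite{WHL}. Given $t_0$, let $W\subset\Lm_1$ be spanned by sufficiently many Fourier modes. For $t\le t_0$, the functional $t^{-1}\E-\A$ is strongly convex along $W^\perp$. Let $q_t(w)$ be its minimum on $w+W^\perp$. The equation $q_{\psi(w)}(w)=0$ defines an $S^1$-invariant $C^1$ function $\psi$ on the part of the unit sphere of $W$ where $q_{t_0}<0$. It is $C^2$ near its critical points, and $\{\psi\le t\}$ is compact for $t<t_0$. The normalized projection is an equivariant homotopy equivalence $X_t\to\{\psi<t\}$. The critical circles of $\psi$ correspond to the iterates $y^m$, with critical value $m\tau$, index $i(y^m)$ and critical group $C_*(y^m)$. Shortest closed characteristics give isolated minima, so they are visible.

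{\bf Proposition 2.2.} {\it (i) If every iterate with period in $[t,t')$ has zero critical group, then $V_t\to V_{t'}$ is an isomorphism.

(ii) $V_t\ne0$ for every $t>0$.

(iii) Let $t<ma<t'$. Suppose that every iterate with period in $[t,t')$ and non-zero critical group is $x^m$ for a shortest $x$, and that no $m$-th root of unity other than $1$ is a multiplier of a shortest $x$. For each shortest $x$, let $N_x\subset\Lm_{ma}$ be the negative spectral subspace of $h$. Suppose that $Q(\dot x+w)<0$ for $w\in N_x$ with $0<\|w\|\le\rho$, and that $\dot x+w$ lies in $X_t$ when $\|w\|=\rho$. Let $B_x$ be the disc bundle over $\R/a\Z$ formed by the time shifts of this disc. Then the natural map
\[
\bigoplus_x H_*(B_x,\partial B_x)\to H_*(X_{t'},X_t)
\]
is an isomorphism.}

{\bf Proof.} Part (i) is Morse theory for $\psi$, whose critical circles are isolated.

For (ii) we may lower $t$ slightly and assume that it is a regular value. Then $X_t$ has the homotopy type of a finite complex. If $V_t=0$, then $X_t$ is acyclic over $\Z_2$, hence over $\Q$. Its rational equivariant cohomology is then that of a point, and no power of the Euler class vanishes on it. This is impossible, because $X_t$ maps equivariantly to the unit sphere of $W$, on which $S^1$ acts without fixed points.

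For (iii), the kernel of $h$ at $x^m$ consists of the velocities of the $ma$-periodic solutions of the linearized equation. By assumption these are $a$-periodic. So the isotropy group $\Z_m$ acts trivially on the kernel, and hence on the characteristic manifold of the equivariant splitting lemma \cite{GrM}. The points of that manifold therefore correspond to $m$-fold iterated loops. On these $\psi\ge ma$, with equality only on critical circles. Thus $C_*(x^m)$ is the homology of the negative disc bundle modulo its boundary.

The reduced Hessian is obtained from $h$ by minimizing along $W^\perp$. Hence $N_x$ projects isomorphically onto a maximal negative subspace, and $B_x$ represents the negative disc bundle once it is shrunk toward its zero section. During this shrinking $\partial B_x$ stays in $X_{ma}$. Together with (i) this proves (iii).\hb

\section{Index jumps and estimates for the linearized flow}

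We recall four facts from index theory. Let $i_\omega(y)$, $\omega\in\U$, be Long's index function for the symplectic path of $y$ with respect to $H^{\alpha/2}$, where $1<\alpha<2$.

(I1) Bott's formula reads $i(y^m)+n=\sum_{\omega^m=1}i_\omega(y)$. The function $i_\omega(y)$ is locally constant away from the multipliers. For $\omega\ne1$ near $1$ it equals $i_1(y)+S^+(y)$, where $i_1(y)\ge n$ and the splitting number $S^+(y)$ is at least $1$. See \S I.7 of \cite{Eke2}, \S1 of \cite{LoZ}, and Chapters 9 and 15 of \cite{Lon}.

(I2) If $y$ is irrationally elliptic, then all the $i(y^m)$ are even. This follows from the iteration formulae in Chapter 8 of \cite{Lon}.

(I3) Suppose that $\Sg$ is non-degenerate and that all the $i(y^m)$ are even. The equivariant Morse relation, cf. \cite{Eke1} and \S5 of \cite{WHL}, says that $\sum_{y,m}q^{i(y^m)}-(1-q^2)^{-1}$ is $(1+q)$ times a series with non-negative coefficients. That series must vanish, so distinct iterates have distinct indices.

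(I4) If $\Sg$ is non-degenerate, then $^\#\J(\Sg)\ge n$, by \cite{LoZ}.

{\bf Lemma 3.1.} {\it Let $y\in\J(\Sg)$ and $k\ge2$. Suppose that $|\chi^k-1|<|\chi-1|$ for every multiplier $\chi\in\U\setminus\{1\}$ of $y$. Then $i(y^{k+1})\ge i(y^{k-1})+2n+2$.}

{\bf Proof.} Write $\chi=e^{2\pi\sqrt{-1}\theta}$ with $0<\theta<1$. Some integer $p$ satisfies $|k\theta-p|<\min\{\theta,1-\theta\}$, so
\[
p-1<(k-1)\theta<p<(k+1)\theta<p+1 .
\]
Thus $\chi$ is not a $(k\pm1)$-th root of unity, and the open arc from $1$ to $\chi$ contains exactly one more $(k+1)$-th root than $(k-1)$-th root. Cut $\U$ at the multipliers. The two kinds of roots are then equally numerous on every arc which does not end at $1$, and the two extra roots lie on arcs ending at $1$. Now apply (I1).\hb

In the rest of the article $T$ is a large real number. {\it The letter $C$ denotes positive exponents which depend only on $n$, and may change from line to line.} The letter $c>0$ and the constants in $O(\cdot)$ may depend on $\Sg$ but not on $T$, so they can be absorbed into powers of $T$. We only consider orbits $z:[0,t]\to\R^{2n}$ with $1\le t\le 2T$ and $\frac12\le H(z)\le2$.

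For $b\in\R$, put $h_b(w)=h(w)+b|v(w)|^2$ on $E_t$. Its operator is $M+K$, where $M$ is multiplication by bounded and uniformly positive definite matrices, and $K$ is an integral operator whose kernel is $O(1+|b|)$. Taylor's formula for $L$ gives
\begin{equation}\label{3.1}
Q(\dot z+w)=Q(\dot z)+dQ(\dot z)w+\tfrac12h(w)+O(\|w\|_\infty\|w\|^2).
\end{equation}
By (\ref{2.2}), an eigenfunction $w$ with eigenvalue $\mu$ has a primitive $\zeta$ satisfying
\begin{equation}\label{3.2}
w=\dot\zeta=JH''(z)\zeta-\mu JH''(z)Jw .
\end{equation}
For $h$ on $\Lm_t$, this primitive is periodic. For $h_b$ on $E_t$, it satisfies
\begin{equation}\label{3.3}
\zeta(0)=-\tfrac12v(w)+bJv(w),\qquad \zeta(t)=\tfrac12v(w)+bJv(w).
\end{equation}

{\bf Lemma 3.2.} {\it On the negative spectral subspace of $h$ on $\Lm_t$ we have $\|w\|_\infty\le T^C\|w\|$. The same holds for $h_b$ on $E_t$ if $|b|\le T^\ell$, with $C$ depending also on $\ell$.}

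{\bf Proof.} An eigenfunction satisfies $(M-\mu)w=\xi-Kw$. Here $\xi=0$ on $E_t$, while on $\Lm_t$ it is the mean value of $Mw+Kw$. For $\mu<0$ this gives $\|w\|_\infty\le T^C\|w\|$. On the negative subspace $\langle Kw,w\rangle\le-c\|w\|^2$, so the Hilbert--Schmidt norm of $K$ bounds its dimension by $T^C$. It remains to expand in an orthonormal basis of eigenfunctions.\hb

{\bf Lemma 3.3.} {\it Let $x$ be shortest and $T=ka$. Suppose that $|\chi^k-1|\le\frac12|\chi-1|$ for every multiplier $\chi\in\U$ of $x$. Then for $m=k\pm1$, every non-zero eigenvalue $\mu$ of $h$ at $x^m$ on $\Lm_{ma}$ satisfies $|\mu|\ge T^{-C}$.}

{\bf Proof.} We have $|\chi^m-1|\ge\frac12|\chi-1|$ for the multipliers on $\U$. So each $m$-th root of unity $\omega\ne1$ has distance at least $c/m$ from the spectrum of $A_x$, and $\|(\omega-A_x)^{-1}\|\le T^C$.

Let $w$ be an eigenfunction with $\|w\|=1$, and let $\zeta$ be as in (\ref{3.2}). The vectors $\zeta_i=\zeta(ia)$, $i\in\Z_m$, satisfy $\zeta_{i+1}-A_x\zeta_i=O(|\mu|)$. Take the discrete Fourier transform. The coefficients with $\omega\ne1$ have size at most $T^C|\mu|$, and the mean value is within $O(|\mu|)$ of $\ker(A_x-I)$. Hence $\zeta$ is within $T^C|\mu|$ of a periodic solution of the linearized equation. By (\ref{3.2}), $w$ is within $T^C|\mu|$ of $\ker h$. Since $w\perp\ker h$, we get $1\le T^C|\mu|$.\hb

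We call an orbit $z:[0,t]\to\R^{2n}$ {\it $\ell$-tame} if every $\zeta\in W^{1,2}([0,t],\R^{2n})$ satisfies
\begin{equation}\label{3.4}
\|\zeta\|_\infty\le T^\ell\left(|\zeta(0)|+|\zeta(t)|+\|\dot\zeta-JH''(z)\zeta\|\right).
\end{equation}
Both end points occur on the right, so this allows hyperbolic behavior.

{\bf Lemma 3.4.} {\it (i) Let $A$ be a $2n\times2n$ matrix with $\|A\|=O(1)$, and let $m=O(T)$. Any vectors $\zeta_0,\dots,\zeta_m$ satisfy
\[
\max_i|\zeta_i|\le T^C\left(|\zeta_0|+|\zeta_m|+\max_i|\zeta_{i+1}-A\zeta_i|\right).
\]
(ii) There is $\ell_0=\ell_0(n)$ with the following property. Fix $\sigma>0$, and suppose $|t-m\sigma|\le\sigma$. If the matrices $D\varphi^\sigma(z(i\sigma))$, $0\le i<m$, are within $T^{-\ell_0}$ of one matrix $A$, then $z$ is $\ell_0$-tame for large $T$. In particular, closed characteristics are $\ell_0$-tame.}

{\bf Proof.} Consider first a scalar equation $\zeta_{i+1}=\chi\zeta_i+r_i$. Solving it forward if $|\chi|\le1$, and backward otherwise, we get $|\zeta_i|\le|\zeta_0|+|\zeta_m|+m\max|r_i|$. Put $A$ in triangular form by a unitary matrix, and apply this to the $2n$ coordinates in turn. This proves (i).

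For (ii), extend $\zeta$ beyond $t$ by the linearized equation if necessary, and put $\zeta_i=\zeta(i\sigma)$. Variation of constants gives
\[
|\zeta_{i+1}-A\zeta_i|\le T^{-\ell_0}|\zeta_i|+O(\|\dot\zeta-JH''(z)\zeta\|).
\]
Apply (i). The first term is absorbed on the left if $\ell_0$ is large, and variation of constants bounds $\zeta$ between the times $i\sigma$.\hb

\section{The flow at an approximate common period}

Let $\nu$ be a large exponent, to be fixed in \S5. Put $\ep=T^{-\nu}$ and $T_\pm=T\pm\ep$. We call $T=ka$, with $k\in\N$, {\it admissible} if

(T1) $\dist(T,\tau\Z)<\ep$ for the action $\tau$ of every visible element of $\J(\Sg)$;

(T2) $|\chi^k-1|\le\frac12|\chi-1|$ for every multiplier $\chi\in\U$ of a shortest closed characteristic.

In this section $T$ is admissible and large. Put $s=T-a$. By (T1), the iterates of visible closed characteristics with period in $[s-c,\,T_-+a)$ are of two kinds. They are the $x^{k-1}$ with $x$ shortest, which have period $s$, and iterates with period in $(T_-,T_+)$.

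For $0<t\le a$, the loops in $\Lm_{T_-+t}$ which close up at time $T_-$ form a subspace $\Lm_{T_-}\times\Lm_t$ of codimension $2n$. By (\ref{2.3}) and (\ref{2.4}), dropping the second loop does not increase $Q$. Intersection with this subspace, i.e., the Gysin map, followed by projection to the first factor, defines the {\it cutting map}
\[
P:V_{T_-+t}\to V_{T_-}
\]
of degree $-2n$. It commutes with adding a zero velocity at the end. By Proposition 2.2 (i), the map $V_{T_+}\to V_{T_-+a}$ is an isomorphism.

{\bf Proposition 4.1.} {\it If $\nu$ exceeds a number depending only on $n$, then $P:V_{T_+}\to V_{T_-}$ is non-zero.}

{\bf Proof.} All the loops below satisfy $\|u\|^2=O(T)$. Stretching from length $T$ to length $T_-$ therefore raises $Q$ by $O(\ep)$. So for large $\nu$, such a loop in $\Lm_T$ with $Q\le-T^{-C}$ belongs to $X_{T_-}$. Fix a shortest $x$, and put $d=i(x^{k-1})+2$.

{\bf Step 1.} {\it A model for $X_{T_-}$.}

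Let $x'$ be any shortest closed characteristic, and let $N_{x'}\subset\Lm_s$ be its negative subspace. By (\ref{3.1}) and Lemmas 3.2 and 3.3, there is $\rho_1=T^{-C}$ such that
\[
Q(\dot x'+w)\le-T^{-C}\|w\|^2\qquad\mbox{for }w\in N_{x'},\ \|w\|\le\rho_1 .
\]
Let $B_{x'}$ be the corresponding disc bundle. Send its point $(\theta,w)$ to the positive multiple $u$ of $\dot x'(\cdot+\theta)+w$ with $\E(u)=s$. Then
\begin{equation}\label{4.1}
\|u-\dot x'(\cdot+\theta)\|_\infty\le T^C\|w\|,\qquad Q(u)\le-T^{-C}\|w\|^2 .
\end{equation}
For a suitable $\delta=T^{-C}$, the boundaries $\partial B_{x'}$ are mapped into
\[
Y_0=\{u\in\Lm_s\,|\,\E(u)=s,\ Q(u)<-\delta\},
\]
which is a deformation retract of $X_t$ for $t=s^2/(s+\delta)$. Attach all the $B_{x'}$ to $Y_0$ by these maps, and call the result $Y$. By (T2), Proposition 2.2 (iii) applies with $m=k-1$. By the five lemma, stretching gives a homology isomorphism $Y\to X_{T_-}$. In particular $\widetilde H_*(Y)\ne0$, by Proposition 2.2 (ii).

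{\bf Step 2.} {\it Coning off $Y$ by the loop $x$.}

Take a point of $Y$, with loop $u$, and take $\lm\in[0,1]$. Put $\kappa=((1-\lm)s+\lm a)/T$. Let $\Gamma\in\Lm_T$ be the loop which traverses $(1-\lm)z_u$ in time $(1-\lm)s/\kappa$, and then $\lm(x-x(0))$ once in time $\lm a/\kappa$. Its velocity takes the values of $\kappa u$ and of $\kappa\dot x$. Hence $\E(\Gamma)=\kappa^2T$, while $\A(\Gamma)=(1-\lm)^2(s-Q(u))+\lm^2a$. It follows that
\begin{equation}\label{4.2}
Q(\Gamma)=(1-\lm)^2Q(u)-\frac{sa}{T}(1-2\lm)^2 .
\end{equation}
At $\lm=0$ the loop $\Gamma$ is the stretching of $u$, and at $\lm=1$ it does not depend on $u$. So $\Gamma$ is a continuous map on the cone $\widehat Y$ over $Y$.

The gradient $\nabla Q$ on $\Lm_T$ has Lipschitz constant $O(T)$. Put $\Gamma'=\Gamma-T^{-2}\nabla Q(\Gamma)$. Then $Q$ does not increase along the segment from $\Gamma$ to $\Gamma'$, and
\begin{equation}\label{4.3}
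Q(\Gamma')\le Q(\Gamma)-\tfrac12T^{-2}\|\nabla Q(\Gamma)\|^2 .
\end{equation}
Over $Y_0$, formula (\ref{4.2}) gives $Q(\Gamma')\le-T^{-C}$. Over a point $(\theta,w)\in B_{x'}$, put
\[
r=\|w\|+|\lm-\tfrac12|,\qquad r'=|x'(\theta)-x(0)| .
\]
By (\ref{4.1}) and (\ref{4.2}) we have $Q(\Gamma)\le-T^{-C}r^2$. If $r\le\frac14$, both pieces of $\Gamma$ last at least $a/3$. Up to an error $T^Cr$, the function $L'(-J\Gamma)-z_\Gamma$ equals $\frac12x'(\theta)$ on the first piece and $\frac12x(0)$ on the second. So (\ref{2.2}) gives $\|\nabla Q(\Gamma)\|\ge cr'-T^Cr$. With (\ref{4.3}), we obtain in all cases
\begin{equation}\label{4.4}
Q(\Gamma')\le-T^{-C}(r^2+r'^2).
\end{equation}

The right hand side vanishes at just one point of $\widehat Y$, namely $x'=x$, $\theta=0$, $w=0$, $\lm=\frac12$. Near this point $\widehat Y$ is a manifold of dimension $d$. Let $\Delta$ be the open ball of radius $\rho$ about it in the coordinates $(\theta,w,\lm)$. Here $\rho$ is a sufficiently high power of $T^{-1}$, depending only on $n$. It is chosen after the exponents $C$ below and before $\nu$. We have
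\begin{equation}\label{4.5}
Q(\Gamma')\le-T^{-C}\rho^2\ \mbox{ on }\widehat Y\setminus\Delta,\qquad
\|2\Gamma'-\dot x\|_\infty\le T^C\rho\ \mbox{ on }\overline\Delta .
\end{equation}
The second estimate follows from (\ref{2.2}), (\ref{4.1}) and the Lipschitz continuity of $\dot x$.

Thus $\Gamma'$ maps $\widehat Y\setminus\Delta$ into $X_{T_-}$. By Step 1 it is non-zero on the reduced homology of the base $Y$. Since $\widehat Y$ is contractible, the reduced homology of $\widehat Y\setminus\Delta$ is generated by $\partial\Delta$. Therefore $\Gamma'|_{\partial\Delta}$ is non-zero in $\widetilde H_{d-1}(X_{T_-})$.

{\bf Step 3.} {\it Replacing $\Gamma'|_{\partial\Delta}$ by a round sphere.}

Since $X_{T_-}$ is a cone, we may use $2\Gamma'$ instead. Write $2\Gamma'=\dot x+w$ on $\partial\Delta$, and let $h$ be the Hessian at $x^k$ on $\Lm_T$. By (\ref{3.1}) and (\ref{4.5}), there is $g=T^{-C}$ such that
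\begin{equation}\label{4.6}
h(w)+g\|w\|^2\le-T^{-C}\rho^2 .
\end{equation}
Let $N$ be the sum of the eigenspaces of $h$ with eigenvalues below $-g$. Shrink the $N^\perp$-component of $w$ linearly to zero. This preserves (\ref{4.6}), and by Lemma 3.2 it keeps $\|w\|_\infty\le T^C\rho$. By (\ref{3.1}) the loops stay in $X_{T_-}$. At the end $w\in N$ and $T^{-C}\rho\le\|w\|\le T^C\rho$, so we may also move radially to $\|w\|=\rho$. We conclude that $\dim N=d$, and that the sphere
\[
S_N=\{\dot x+w\,|\,w\in N,\ \|w\|=\rho\}
\]
is non-zero in $\widetilde H_{d-1}(X_{T_-})$.

{\bf Step 4.} {\it The class of $S_N$ is in the image of $P$.}

Let $h'$ be the Hessian at $x^{k+1}$ on $\Lm_{T+a}$. Extend the elements of $N$ by zero, so that $h'=h$ on $N$. By Lemma 3.1, the negative subspace of $h'$ has dimension at least $d+2n$. It therefore contains a $2n$-dimensional subspace $N_1$ which is $h'$-orthogonal to $N$. By Lemmas 3.2 and 3.3, on $N\oplus N_1$ we have
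\[
h'(w)\le-T^{-C}\|w\|^2,\qquad \|w\|_\infty\le T^C\|w\| .
\]
Hence $Q\le-T^{-C}\rho^2$ on the sphere of radius $\rho$ about $\dot x$ in $\dot x+(N\oplus N_1)$. After an arbitrarily small perturbation of $N_1$, which preserves this property, the map $w\mapsto\int_0^Tw$ is an isomorphism $N_1\to\R^{2n}$.

Now stretch the part $[0,T]$ of each loop to length $T_-$, and leave the last part unchanged. The sphere then lies in $X_{T_-+a}$. It meets $\Lm_{T_-}\times\Lm_a$ transversally, and the intersection projects homeomorphically onto $S_N$. So $P$ is non-zero on $V_{T_-+a}$, and hence on $V_{T_+}$.\hb

Fix a homogeneous class $e\in V_{T_+}$ with $Pe\ne0$, and let $D$ be its degree. Fix also a linear form $\eta$ on $V_{T_-}$, supported in degree $D-2n$, with $\eta(Pe)=1$.

Let $S:\R^{2n}\to\R$ be continuous, and put $F=Q+S\circ v$. For $\alpha<\beta$, let
\[
{\cal V}_q(t)=H_q(\{F<\beta\},\{F<\alpha\}),
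\]
where the sublevel sets are taken in $E_t$.

{\bf Proposition 4.2.} {\it For all $S$, $\alpha$ and $\beta$, the map ${\cal V}_q(T_-)\to{\cal V}_q(T_+)$ induced by stretching is zero unless $q=D$.}

{\bf Proof.} We first define a map
\[
G:{\cal V}_{q+D}(T_-+T_+)\to{\cal V}_q(T_+).
\]
The paths which close up at time $T_-$ form the subspace $\Lm_{T_-}\times E_{T_+}$ of codimension $2n$. On it $F(u*w)=Q(u)+F(w)$. So its intersection with $\{F<\gamma\}$ is contained in the open set
\[
U_\gamma=(X_{T_-}\times E_{T_+})\cup(\Lm_{T_-}\times\{F<\gamma\}).
\]
By excision and the K\"unneth formula, $H_*(U_\beta,U_\alpha)=V_{T_-}\otimes{\cal V}_*(T_+)$. Let $G$ be the Gysin map, followed by this inclusion and then by $\eta\otimes{\rm id}$.

Let $\xi\in{\cal V}_q(T_-)$. For small $\delta>0$ it comes from a class of the pair $(\{F<\beta-\delta\},\{F<\alpha-\delta\})$. Fix $R>\beta-\alpha$. By homogeneity, we may regard $e$ as a class of the pair $(\{Q<\delta\},\{Q<-R\})$ in $\Lm_{T_+}$. By (\ref{2.3}), the map $(u,w)\mapsto u*_\theta w$ sends $\xi\times e$ to a class $\xi'\in{\cal V}_{q+D}(T_-+T_+)$. This class does not depend on $\theta\in[0,T_-]$. We compute $G\xi'$ at both ends of the interval. In both cases the insertion is a linear embedding transverse to $\Lm_{T_-}\times E_{T_+}$.

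At $\theta=0$ the path is $w*u$. It closes up at time $T_-$ exactly when $w=w'*w''$ with $w'\in\Lm_{T_-}$ and $w''\in\Lm_{2\ep}$. By (\ref{2.4}) we may shrink $w''$ to zero without increasing $F$. The loops $w'$ then represent $Pe$, and the remaining paths are $0*u$. As $\eta(Pe)=1$, the class $G\xi'$ is the image of $\xi$ under adding a zero velocity at the beginning. This equals its image under stretching.

At $\theta=T_-$ the path is $u*w$, and the condition is $v(u)=0$. Then $F(u)=Q(u)+S(0)$ and $F(w)=Q(w)+S(0)$. If $S(0)\ge\beta$, then $u\in X_{T_-}$. If $S(0)<\alpha$, then $F(w)<\alpha$ for small $\delta$. In these two cases the whole cycle lies in $U_\alpha$, so $G\xi'=0$.

If $\alpha\le S(0)<\beta$, take $\delta<\beta-S(0)$. The pair containing $u$ is then mapped into $(\Lm_{T_-},X_{T_-})$, and the pair containing $w$ into $(\{F<\beta\},\{F<\alpha\})$. So the resulting class in $V_{T_-}\otimes{\cal V}_*(T_+)$ is a product whose first factor has degree $q-2n$. The form $\eta$ vanishes on that factor unless $q=D$.\hb

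{\bf Proposition 4.3.} {\it For every $\ell\ge1$ there is $\nu(n,\ell)$ with the following property. Let $\nu\ge\nu(n,\ell)$, let $T$ be admissible and large, and let $z:[0,t]\to\R^{2n}$ be an $\ell$-tame orbit with $t\in[T_-,T_+]$. Then
\[
\|D\varphi^t(z(0))-I\|\le T^{-\ell}.
\]
Moreover, for some $b\in\R$ the form $h_b$ on $E_t$ is non-degenerate of index $D$.}

{\bf Proof.} In this proof the exponents $C$ may depend on $\ell$. Put $A=D\varphi^t(z(0))$ and $b_0=T^{\ell+1}$.

{\bf Step 1.} {\it A spectral gap for most $b$.}

Call $b$ {\it exceptional} if $h_b$ is degenerate. By (\ref{3.2}) and (\ref{3.3}), this means that
\begin{equation}\label{4.7}
\tfrac12(A+I)\zeta_0=bJ(A-I)\zeta_0\qquad\mbox{for some }\zeta_0\ne0 .
\end{equation}
A non-zero kernel element has $v(w)\ne0$, since otherwise $\zeta(0)=0$. So the index of $h_b$, which is non-increasing in $b$, drops at each exceptional value. As $v$ has rank $2n$, there are at most $2n$ such values.

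Let $|b|\le b_0+2$, and let $w$ be an eigenfunction with eigenvalue $\mu$ and $\|w\|=1$. By (\ref{3.2})--(\ref{3.4}),
\[
1\le T^C(|v(w)|+|\mu|).
\]
The eigenvalues near zero are isolated and have finite multiplicity. They form analytic branches in $b$, with $d\mu/db=|v(w)|^2$. So a branch moves with speed at least $T^{-C}$ as long as $|\mu|$ is below a suitable $T^{-C}$. Consequently there is $g=T^{-C}$ such that $h_b$ has no spectrum in $[-g,g]$ whenever $|b|\le b_0+1$ and $b$ has distance more than $1/(8n)$ from the exceptional values. Such values of $b$ exist in $[b_0,b_0+1]$ and in $[-b_0-1,-b_0]$.

{\bf Step 2.} {\it For these $b$, the index of $h_b$ is $D$.}

Choose
\[
S(v)=-\tfrac12J(z(0)+z(t))\cdot v+\tfrac b2\,|v-z(t)+z(0)|^2 .
\]
By (\ref{2.2}), $\dot z$ is a critical point of $F=Q+S\circ v$ on $E_t$, with formal Hessian $h_b$. Let $F_0=F(\dot z)$, and let $E^\pm$ be the positive and negative spectral subspaces. We claim that for some $\rho=T^{-C}$,
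\begin{equation}\label{4.8}
\pm\left(F(\dot z+w)-F_0\right)\ge\tfrac g8\|w\|^2\qquad\mbox{for }w\in E^\pm,\ \|w\|\le\rho .
\end{equation}
On $E^-$ this follows from (\ref{3.1}) and Lemma 3.2.

On $E^+$ more care is needed, since $F$ need not be $C^2$ on $L^2$. For $\kappa>0$, write $w=w_1+w_2$, where $w_2$ is the restriction of $w$ to the set $\{|w|>\kappa\}$. Then $\|w_2\|_{L^1}\le\|w\|^2/\kappa$. Use Taylor's formula for $L$ where $|w|\le\kappa$, and uniform convexity elsewhere. Since the kernel of $K$ is bounded by $T^C$, we get
\[
F(\dot z+w)-F_0\ge\tfrac12h_b(w_1)-O(\kappa)\|w_1\|^2+c\|w_2\|^2-T^C\|w\|^3/\kappa .
\]
The $E^-$-components of $w_1$ and $w_2$ are opposite. By Lemma 3.2 their norm is at most $T^C\|w_2\|_{L^1}$. Hence
\[
h_b(w_1)\ge g\|w_1\|^2-T^C\|w\|^4/\kappa^2 .
\]
Taking $\kappa$ to be a small constant multiple of $g$, and then $\rho$ small, proves (\ref{4.8}).

Identify $E_{T_\pm}$ with $E_t$ by stretching. The functionals on them become
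\[
F_\pm=F+(t/T_\pm-1)\E .
\]
Then $F_+\le F\le F_-$, and $F_\pm=F+O(\ep)$ on the unit ball about $\dot z$. Take $\alpha=F_0-g\rho^2/16$ and $\beta=F_0+g\rho^2/16$, and take $\nu$ so large that $\ep\le g\rho^2/T$.

By (\ref{4.8}), the disc of radius $\rho$ in $\dot z+E^-$ is a cycle of the pair $(\{F_-<\beta\},\{F_-<\alpha\})$. On the closed ball of radius $\rho$ in $\dot z+E^+$ we have $F_+>\alpha$, and on its boundary $F_+>\beta$. So this ball meets $\{F_+<\beta\}$ in a closed submanifold without boundary, of codimension $\dim E^-$, which misses $\{F_+<\alpha\}$. The disc intersects this submanifold once, transversally. Its class therefore remains non-zero in the homology of $(\{F_+<\beta\},\{F_+<\alpha\})$. Proposition 4.2 gives $\dim E^-=D$.

{\bf Step 3.} {\it Conclusion.}

The index of $h_b$ takes the same value at some $b\ge b_0$ and at some $b\le-b_0$. So $[-b_0,b_0]$ contains no exceptional value. In particular $A+I$ is invertible. Since $A$ is symplectic, the matrix $R=2J(A-I)(A+I)^{-1}$ is symmetric. By (\ref{4.7}), its non-zero eigenvalues are the reciprocals of the exceptional values. Hence $\|R\|\le1/b_0$, and
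\[
\|A-I\|\le\frac{\|A+I\|}{2b_0}\le\frac{\|A-I\|+2}{2b_0}.
\]
This gives $\|A-I\|\le2/b_0\le T^{-\ell}$.\hb

\section{Proofs of the main theorems}

Fix an exponent $\ell\ge\ell_0$ which is large compared with the exponents $C$ of this section. Those depend only on $n$, and not on $\ell$. Put $\nu=\nu(n,\ell)$ and $\nu_n=\nu+1$, and assume the hypothesis of Theorem 1.1.

We first check that for each $r\in\N$ there are arbitrarily large $T$ such that $T$ and $rT$ are both admissible. Take $T'$ satisfying (\ref{1.2}) with exponent $\nu+1$, and let $k'a$ be the multiple of $a$ nearest to $T'$. Since $a$ is a visible action, $\dist(k'a,\tau\Z)\le2(T')^{-\nu-1}$ for every visible action $\tau$. By Dirichlet's theorem there is a positive integer $q$, bounded independently of $T'$, such that
\[
|\chi^{qk'}-1|\le\frac{|\chi-1|}{2r}
\]
for all the multipliers in (T2). Then $T=qk'a$ has the required property when $T'$ is large.

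{\bf Proof of Theorem 1.2.} Let $(\tau,y)\in\J(\Sg)$ be arbitrary, and put $p_0=y(0)$.

{\bf Claim 1.} {\it $A_y$ is diagonalizable over the complex numbers, and its eigenvalues lie on $\U$.}

Let $T$ be admissible and large. By Lemma 3.4 and Proposition 4.3 we have $\|D\varphi^T(p_0)-I\|\le T^{-\ell}$. By (\ref{2.1}), $y(T)=y(0)+O(T^{-\ell})$. As $y$ is an embedded closed curve, there is an integer $m$ with
\begin{equation}\label{5.1}
T=m\tau+O(T^{-\ell}),\qquad A_y^m=I+O(T^{-\ell}).
\end{equation}
So $A_y^m\to I$ along a sequence $m\to\infty$. This excludes eigenvalues off $\U$ and non-trivial Jordan blocks.

{\bf Claim 2.} {\it For every $r\in\N$, the space $E=\ker(A_y^r-I)$ has dimension two.}

Put $f=\varphi^{r\tau}$, and let $\Pi$ be the spectral projection of $Df(p_0)=A_y^r$ for the eigenvalue $1$. By Claim 1 its image is $E$. By the implicit function theorem, the equation
\[
(I-\Pi)(f(p)-p)=0
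\]
defines near $p_0$ a connected submanifold ${\cal M}$ of dimension $\dim E$. For $p\in{\cal M}$, let $A_p=Df(p)$. Let $\Pi_p$ be the spectral projection of $A_p$ for the eigenvalues in a fixed small disc about $1$, and let $B_p$ be the restriction of $A_p$ to the image of $\Pi_p$. Shrink ${\cal M}$ so that on it $\Pi_p$ is continuous, $\|\Pi_p-\Pi\|\le\frac12$, and $\frac12\le H\le2$. Note that ${\cal M}$ does not depend on $T$. We shall prove that $f$ fixes ${\cal M}$ pointwise.

Let $T$ and $rT$ be admissible and large, and let $m$ be as in (\ref{5.1}). Put $\delta(p)=|f(p)-p|$. Let $\Omega$ be the set of $p\in{\cal M}$ such that
\begin{equation}\label{5.2}
\delta(p)\le T^{-\ell/2},\qquad \|A_p^m-I\|\le\frac12,\qquad \|B_p-I\|\le\frac1{2m}.
\end{equation}
It is closed in ${\cal M}$ and contains $p_0$. To see that it is open, we show that the three inequalities are strict at every $p\in\Omega$.

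Fix $p\in\Omega$ and write $\delta=\delta(p)$. Lemma 3.4 (i), applied to the sequences $A_p^i\zeta_0$, gives $\|A_p^i\|\le T^C$ for $0\le i\le m$. The vectors $d_i=f^i(p)-p$ satisfy
\[
d_{i+1}=d_1+A_pd_i+O(|d_i|^2).
\]
Since $\ell$ is large, induction gives $|d_i|\le T^C\delta$ for $i\le m$, and
\begin{equation}\label{5.3}
d_m=\sum_{i=0}^{m-1}A_p^id_1+O(T^C\delta^2).
\end{equation}
Therefore $\|Df(f^i(p))-A_p\|\le T^C\delta$ for $i\le m$. This implies $Df^m(p)=A_p^m+O(T^C\delta)$. By Lemma 3.4 (ii), it also implies that the orbit of $p$ on $[0,rT]$ is tame.

Apply Proposition 4.3 at the admissible time $rT$, which differs from $mr\tau$ by $O(T^{-\ell})$. Together with (\ref{2.1}), this gives
\begin{equation}\label{5.4}
Df^m(p)=I+O(T^{-\ell}),\qquad d_m=O(T^{-\ell}).
\end{equation}
In particular $\|A_p^m-I\|\le T^{C-\ell/2}$, so the second inequality of (\ref{5.2}) is strict.

Put $Z=\sum_{i=0}^{m-1}B_p^i$. By (\ref{5.2}) we have $\|Z/m-I\|\le\exp(\frac12)-1<\frac23$, so $\|Z^{-1}\|\le3/m$. Hence
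\[
\|B_p-I\|=\|Z^{-1}(B_p^m-I)\|\le\frac3m\,T^{C-\ell/2}<\frac1{2m}.
\]
Finally, $d_1\in E$, so $|\Pi_pd_1|\ge\delta/2$. Apply $Z^{-1}\Pi_p$ to (\ref{5.3}) and use (\ref{5.4}). We get $\delta\le O(T^{-\ell})+T^C\delta^2$. Since $\delta\le T^{-\ell/2}$, it follows that $\delta=O(T^{-\ell})$. So the first inequality of (\ref{5.2}) is strict as well.

Thus $\Omega={\cal M}$. Letting $T\to\infty$, we find $f(p)=p$ for all $p\in{\cal M}$. But the fixed points of $f$ lie in the cones over the finitely many closed characteristics, and these cones have dimension two. So $\dim E\le2$. As $E$ contains $y(0)$ and $\dot y(0)$, Claim 2 follows.

By the two claims, the linearized Poincar\'e map of $y$ is diagonalizable, its eigenvalues lie on $\U$, and none of them is a root of unity. Such a symplectic map is conjugate to a direct sum of irrational rotations. This proves Theorem 1.2.\hb

{\bf Proof of Theorem 1.1.} By Theorem 1.2, $\Sg$ is non-degenerate. So $^\#\J(\Sg)\ge n$ by (I4). By (I2) and (I3), the indices of all the iterates are even and pairwise distinct.

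A non-degenerate critical circle has non-zero critical group over $\Z_2$, by the Thom isomorphism. Hence every $(\tau,y)\in\J(\Sg)$ is visible. Fix a large admissible $T$, and let $D$ be the degree chosen for it in \S4. By (T1), each $y$ has an iterate $y^m$ of period $t\in(T_-,T_+)$. By Proposition 4.3, some $h_b$ along this iterate is non-degenerate of index $D$ on $E_t$. Its restriction to the subspace $\Lm_t$ of codimension $2n$ is $h$, which has index $i(y^m)$ and a two-dimensional kernel. A subspace on which $h_b\le0$ has dimension at most $D$. Therefore
\[
D-2n\le i(y^m)\le D-2 .
\]
This interval contains at most $n$ even integers, and different $y$ give different ones. So $^\#\J(\Sg)\le n$, which proves Theorem 1.1.\hb

Corollary 1.3 is the contrapositive of the two theorems.

\begin{thebibliography}{CGG2}

\bibitem[AbK]{AbK} A. Abbondandolo and J. Kang, Symplectic homology of convex domains and Clarke's duality. {\it Duke Math. J.} 171 (2022).

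\bibitem[Bra]{Bra} B. Bramham, Pseudo-rotations with sufficiently Liouvillean rotation number are $C^0$-rigid. {\it Invent. Math.} 199 (2015).

\bibitem[ChS]{ChS} M. Chas and D. Sullivan, String topology. arXiv:math/9911159.

\bibitem[CGG1]{CGG1} E. \c Cineli, V. L. Ginzburg and B. Z. G\"urel, Closed orbits of dynamically convex Reeb flows: towards the HZ- and multiplicity conjectures. arXiv:2410.13093.

\bibitem[CGG2]{CGG2} E. \c Cineli, V. L. Ginzburg and B. Z. G\"urel, On the Hofer--Zehnder conjecture for Reeb flows without symmetry. arXiv:2611.17542.

\bibitem[Eke1]{Eke1} I. Ekeland, Une th\'eorie de Morse pour les syst\`emes hamiltoniens convexes. {\it Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 1 (1984).

\bibitem[Eke2]{Eke2} I. Ekeland, {\it Convexity Methods in Hamiltonian Mechanics}. Springer, Berlin, 1990.

\bibitem[EkH]{EkH} I. Ekeland and H. Hofer, Convex Hamiltonian energy surfaces and their periodic trajectories. {\it Comm. Math. Phys.} 113 (1987).

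\bibitem[GiG]{GiG} V. L. Ginzburg and B. Z. G\"urel, Hamiltonian pseudo-rotations of projective spaces. {\it Invent. Math.} 214 (2018).

\bibitem[GiS]{GiS} V. L. Ginzburg and J. Shon, On the filtered symplectic homology of prequantization bundles. {\it Internat. J. Math.} 29 (2018).

\bibitem[GoH]{GoH} M. Goresky and N. Hingston, Loop products and closed geodesics. {\it Duke Math. J.} 150 (2009).

\bibitem[GrM]{GrM} D. Gromoll and W. Meyer, Periodic geodesics on compact Riemannian manifolds. {\it J. Differential Geom.} 3 (1969).

\bibitem[HWZ]{HWZ} H. Hofer, K. Wysocki and E. Zehnder, The dynamics on three-dimensional strictly convex energy surfaces. {\it Ann. of Math.} 148 (1998).

\bibitem[Kat]{Kat} A. Katok, Ergodic perturbations of degenerate integrable Hamiltonian systems. {\it Izv. Akad. Nauk SSSR Ser. Mat.} 37 (1973).

\bibitem[LiO]{LiO} L. Liu and Y. Ou, Three elliptic closed characteristics on the non-degenerate compact convex hypersurfaces in $\R^6$. arXiv:2603.12656.

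\bibitem[Lon]{Lon} Y. Long, {\it Index Theory for Symplectic Paths with Applications}. Birkh\"auser, Basel, 2002.

\bibitem[LoZ]{LoZ} Y. Long and C. Zhu, Closed characteristics on compact convex hypersurfaces in $\R^{2n}$. {\it Ann. of Math.} 155 (2002).

\bibitem[New]{New} M. H. A. Newman, A theorem on periodic transformations of spaces. {\it Quart. J. Math.} 2 (1931).

\bibitem[Shi]{Shi} T. Shibata, A strictly convex $C^2$ energy hypersurface in $\R^4$ without elliptic Reeb orbits. arXiv:2612.21436.

\bibitem[Wan]{Wan} W. Wang, Stability of closed characteristics on symmetric compact convex hypersurfaces in $\R^{2n}$. arXiv preprint, 2008.

\bibitem[WHL]{WHL} W. Wang, X. Hu and Y. Long, Resonance identity, stability and multiplicity of closed characteristics on compact convex hypersurfaces. {\it Duke Math. J.} 139 (2007).

\end{thebibliography}

\end{document}
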